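\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The density of states of random band matrices with Bernoulli entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For band matrices of large width $W$ whose entries are random signs, we prove that in the bulk of the spectrum the density of states exists, is bounded uniformly in $W$, and has an asymptotic expansion to all orders in $1/W$. The expansion holds for the average spectral measure at every scale $\epsilon>0$.
\end{abstract}

\section{Introduction}

Let $W\in\mathbb N$ be large, and let $H$ be the random operator on $\ell^2(\mathbb Z)$ with entries
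\begin{equation}\label{eq:H}
H_{xy}=H_{yx}=\begin{cases}\frac{\pm1}{2\sqrt{2W-1}},&0<|x-y|\le W,\\ 0,&\text{otherwise.}\end{cases}
\end{equation}
The signs above the diagonal are independent and unbiased, and $\langle\cdot\rangle$ stands for the expectation. The Stieltjes transform of the average spectral measure and the density of states are
\[
g(z)=\big\langle (H-z)^{-1}_{00}\big\rangle,\qquad \rho(E)=\lim_{\epsilon\to+0}\frac1\pi\Im g(E+i\epsilon).
\]
According to a conjecture recorded by Sodin \cite{S}, the limit exists, is bounded uniformly in $W$, and has an expansion
\[
\rho(E)\sim a_0(E)+\frac{a_1(E)}W+\frac{a_2(E)}{W^2}+\cdots,\qquad a_0(E)=\frac2\pi\sqrt{1-E^2}.
\]
Let $A_0(z)=\int_{-1}^1 a_0(E)(E-z)^{-1}dE$. The main theorem of \cite{S} states that $\Im g=\Im A_0+O(1/W)$ at $E+i\epsilon$, provided that $|E|<1$ and $\epsilon\ge W^{-0.99}$. We remove the restriction on $\epsilon$ and obtain all the terms. This proves the conjecture in the bulk.

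\begin{thm*}\hfill
\begin{enumerate}
\item For every $R>0$ and $W\ge W_0(R)$, the function $g$ extends continuously from the upper half-plane to $[-R,R]$. Thus $\rho$ exists at every point of $[-R,R]$ and is continuous there.
\item There are functions $A_1,A_2,\dots$, independent of $W$ and analytic in a neighbourhood of $\{|\Re z|<1,\ \Im z\ge0\}$, such that for $K\ge1$, $\kappa>0$, $W\ge W_0(1)$, $|E|\le1-\kappa$ and every $\epsilon>0$,
\begin{equation}\label{eq:main}
\Big|g(E+i\epsilon)-\sum_{j<K}\frac{A_j(E+i\epsilon)}{W^j}\Big|\le\frac{C(K,\kappa)}{W^K}.
\end{equation}
In particular, with $a_j=\Im A_j/\pi$,
\[
\Big|\rho(E)-\sum_{j<K}\frac{a_j(E)}{W^j}\Big|\le\frac{C(K,\kappa)}{W^K}.
\]
\end{enumerate}
\end{thm*}

The semicircle law at fixed $\epsilon$ is due to Bogachev, Molchanov and Pastur \cite{BMP}. Erd\H os, Yau and Yin \cite{EYY} proved a local law at scales slightly above $W^{-1}$. The local laws of Yau and Yin \cite{YY}, for a Gaussian block model, and of Erd\H os and Riabov \cite{ER}, for general entries, reach $\epsilon\ge W^{-2+\delta}$. To our knowledge this is the smallest scale previously accessible for (\ref{eq:H}). Below $W^{-2}$, the level spacing in a localisation volume, the resolvent is not expected to concentrate.

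Pointwise asymptotics of $\rho$ are known for Gaussian entries. For a special covariance they were found by supersymmetric methods: by Disertori, Pinson and Spencer \cite{DPS} in dimension three, by Disertori and Lager \cite{DL} in dimension two, and by M.~and T.~Shcherbina \cite{SS} and Disertori, Lohmann and Sodin \cite{DLS} in dimension one. Fan and Zou \cite{FZ} recently proved convergence to the semicircle density for a Gaussian block model, using the local law and the smoothing provided by the Gaussian trace.

These arguments do not apply to (\ref{eq:H}), where the entries are discrete and the diagonal vanishes. Even absolute continuity is an issue, as it is for the Anderson--Bernoulli model. For that model, Shubin, Vakilian and Wolff \cite{SVW} derived H\"older continuity from an uncertainty principle, and Bourgain \cite{Bo} proved smoothness for certain algebraic couplings.

We follow \cite{SVW} in applying an uncertainty principle to a transfer operator, which we write in supersymmetric form as in Campanino and Klein \cite{CK}. The main new estimate, Proposition~\ref{p:diff}, gains a power of $W$ at every site where the field is large, however large it is. The second part of the theorem also uses the local law of \cite{ER} and the matrix concentration results of \cite{BBH,BH}, which are stated where they are needed.

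\vspace{2mm}\noindent
Section~\ref{s:prel} fixes the notation and explains the plan. Section~\ref{s:plane} contains two lemmas on vectors in the plane, from which the main estimate is derived in Section~\ref{s:diff}. Sections~\ref{s:cont}, \ref{s:exp} and~\ref{s:cross} treat the scales below, above and near $W^{-2}$, respectively. The theorem is assembled in Section~\ref{s:pf}, and Section~\ref{s:rem} says what remains open.

\section{Complex potentials, and the plan of the proof}\label{s:prel}

From now on we multiply $H$ by $2\sqrt{1-1/(2W)}$. The non-zero entries become $\pm\sigma$, where $\sigma=(2W)^{-1/2}$, and the bulk becomes $(-2,2)$. The factor is analytic in $1/W$, so it suffices to prove the theorem in this normalisation.

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(W^{-K})$ for every $K$. We write $\|\psi\|_U=\|\psi\one_U\|$, and $H_{UV}$ for a submatrix. A \emph{block} is an interval of $W$ sites. Always $\|H\|\le\sqrt{2W}$, and a standard net argument gives, for an interval $U$ of at most $8W$ sites,
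\begin{equation}\label{eq:norm}
\mathbb P\{\|H_{UU}\|>t\}\le e^{-ct^2W},\qquad t\ge C.
\end{equation}

A \emph{potential} is a bounded diagonal operator $Z=(z_x)$ with $\inf\Im z_x>0$. Put $G=G^Z=(H-Z)^{-1}$ and $g(Z)=\langle G^Z_{00}\rangle$. The identity $\sum\Im z_x|\psi_x|^2=-\Im\psi^*(H-Z)\psi$ implies
\begin{equation}\label{eq:ward}
\|G_{UU}\|\le\big(\inf_U\Im z_x\big)^{-1},\qquad \sum_y\Im z_y\,|G_{xy}|^2\le|G_{xx}|.
\end{equation}
For a bounded function $v\ge0$ on $\mathbb Z$, let $\Delta[v]F(Z)=F(Z)-F(Z+iv)$. Then
\begin{equation}\label{eq:rich}
F(Z)=\sum_{j=1}^k(-1)^{j-1}\binom kjF(Z+ijv)+\Delta[v]^kF(Z).
\end{equation}
So a bound on a high-order difference lets us increase the imaginary part of the potential. Fix
\[
\delta=10^{-4},\qquad \eta_-=W^{-2-2\delta},\qquad \eta_+=W^{-2+\delta},\qquad \Lambda=[-W^2,W^2].
\]
We shall use (\ref{eq:rich}) twice: to pass from an arbitrary $\epsilon>0$ to $\eta_-$ on $\Lambda$, and then from $\eta_-$ to $\eta_+$ on the middle part of $\Lambda$. At scale $\eta_+$ the local law justifies perturbation theory.

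\section{Auxiliary statements in the plane}\label{s:plane}

Set $n=\lfloor W/\log^3W\rfloor$ and $\nu=\lceil200\log W\rceil$. To a finite family $\omega$ of non-zero vectors in $\mathbb R^2$ we attach the function
\[
b(u)=\exp\Big(-\frac18\sum_{p\in\omega}\sin^2(u\cdot p)\Big)
\]
and three sets $\Omega_0,\Omega_1,\Omega_2$.

The \emph{scale} of $u\ne0$ is $s(u)=\lfloor\log_2\|u\|_\infty\rfloor$. Let $\Omega_0$ be the set of $u$ such that the members of $\omega$ have more than $\nu$ distinct scales $\ge s(u)$.

For $e\in\mathbb R^2$, let $q(e)$ be the $n$-th largest of the numbers $|e\cdot p|$, $p\in\omega$ (zero if there are fewer than $n$). The set
\[
\mathcal K=\{u:\ |e\cdot u|\le q(e)\text{ for all }e\}
\]
is compact, convex and symmetric. Choose, measurably, an orthonormal basis $e_1,e_2$ such that $r_1e_1$ is a longest vector of $\mathcal K$. Let $r_2=\max_{\mathcal K}|u\cdot e_2|$, and let $\mathcal Q$ be the box $[-r_1,r_1]\times[-r_2,r_2]$ in this basis. Then $\frac13\mathcal Q\subset\mathcal K\subset\mathcal Q$. Put
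\[
\Omega_1=\{|u|\le10r_1\},\qquad\Omega_2=10\mathcal Q.
\]
A pair $(u,u')$ is \emph{regular} for $\omega$ if one of $u,u'$ lies in $\Omega_0$, or if both lie in $\Omega_1$ and one lies in $\Omega_2$. The three sets cut the plane into at most eight \emph{cells}, and regularity depends only on the cells of $u$ and $u'$.

Let $\mathcal F$ be the unitary Fourier transform on $L^2(\mathbb R^2)$, with either sign.

\begin{lemma}\label{l:step}
Let $(\Gamma,\Gamma')$ be a regular pair of cells, let $1/W\le\eta\le1$, and let $d(u)=\min(1,\eta(1+|u|^2/\sigma))$. Then
\[
\|\one_{\Gamma'}\,b\,\mathcal F\,b\,d\,\one_\Gamma\|\le C\sigma\eta^{1/4}\log^3W.
\]
\end{lemma}

\begin{proof}
Suppose first that one of the cells lies in $\Omega_0$. If $s_0$ is the $(\nu+1)$-st largest scale in $\omega$, then $\|u\|_\infty<2^{s_0+1}$ on $\Omega_0$. Choose $k\ge(\nu-3)/6$ members $p_j$ of $\omega$ whose scales are distinct, at least $s_0+4$ and congruent modulo $3$, and whose largest coordinate has the same index. We have
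\[
b(u)^2\le\prod_{j\le k}\Big(\frac9{10}+\frac1{10}\cos(2u\cdot p_j)\Big).
\]
The constant term of this Riesz product is $(9/10)^k\le W^{-2}$, and all its other frequencies have sup norm above $2^{s_0+2}$. The latter are orthogonal to $|\mathcal Ff|^2$ when $f$ is supported in $\Omega_0$. Hence $\|b\mathcal F\one_{\Omega_0}\|\le1/W$. This bound or its adjoint gives the claim.

In the remaining case we may assume $r_2>0$, since otherwise $\Omega_2$ is a null set. We work in the basis $e_1,e_2$, and write $\Box_\alpha=[-\alpha_1,\alpha_1]\times[-\alpha_2,\alpha_2]$. We need two bounds in the spirit of Hal\'asz \cite{Ha}: uniformly in $u$,
\begin{equation}\label{eq:thin}
\int_{|t|\le1/r_1}b(u+te_1)^2dt\le\frac C{r_1\sqrt n},\qquad
\int_{u+\Box_{(1/r_1,1/r_2)}}b^2\le\frac C{r_1r_2n}.
\end{equation}
For the first, apply H\"older's inequality to $n$ members of $\omega$ with $|p\cdot e_1|\ge r_1$. For the second, rescale so that $r_1=r_2=1$; then $q(e)\ge|e|/3$. Form $\lfloor n/2\rfloor$ disjoint pairs $(p,p')$ by repeatedly taking a longest unused $p\in\omega$ and an unused $p'$ at distance at least $1/3$ from $\mathbb Rp$. Each matrix $(p,p')$ has least singular value at least $1/5$. So $\exp(-cn[\sin^2(u\cdot p)+\sin^2(u\cdot p')])$ has a period cell of bounded diameter, and its mean is $O(1/n)$. H\"older's inequality over the pairs gives the bound.

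Next we recall the double large sieve of Bombieri and Iwaniec \cite{BI}. If $\mu,\mu'$ are finite measures on $\Box_\alpha,\Box_\beta$, then the kernel $e^{\pm iu\cdot u'}$ defines an operator from $L^2(\mu)$ to $L^2(\mu')$ of squared norm at most
\begin{equation}\label{eq:sieve}
C(1+\alpha_1\beta_1)(1+\alpha_2\beta_2)\,\sup_u\mu(u+\Box_{1/\beta})\,\sup_u\mu'(u+\Box_{1/\alpha}).
\end{equation}
Indeed, take $\varphi$ supported in $\Box_{1/\beta}$ with $|\varphi|\le C\beta_1\beta_2$ and $|\hat\varphi|\ge1$ on $\Box_\beta$. The function $h=\varphi*(f\mu)$ is supported in $\Box_{\alpha+1/\beta}$, and Cauchy--Schwarz gives $\|h\|_2^2\le C\beta_1\beta_2\sup\mu(u+\Box_{1/\beta})\|f\|^2_{L^2(\mu)}$. Now bound $\int|\hat h|^2d\mu'$ by the Plancherel--P\'olya inequality.

We first estimate the operator without $d$; by symmetry, assume $\Gamma\subset\Omega_2$. Apply (\ref{eq:sieve}) to the restrictions of $b^2du$ to $\Gamma$ and $\Gamma'$, with $\alpha=10(r_1,r_2)$ and $\beta=10(r_1,r_1)$. By (\ref{eq:thin}), the squared norm is at most
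\begin{multline*}
C(1+r_1^2)(1+r_1r_2)\min\Big(r_2,\frac1{r_1}\Big)\min\Big(r_1,\frac1{r_1\sqrt n}\Big)\frac1{r_1r_2n}\\
\le C\sigma^2\log^6W\,\big(\sigma+\min(1,\sigma/r_1^2)\big).
\end{multline*}
If $r_1^2\ge\sigma\eta^{-1/2}$, the last bracket is at most $2\eta^{1/2}$. Otherwise $d\le C\eta^{1/2}$ on $\Omega_1$.
\end{proof}

The second lemma shows that, along any sequence of vectors, most pairs are regular.

\begin{lemma}\label{l:comb}
Let $(u_x,u'_x)$ be a finite sequence of pairs of non-zero vectors. For each $x$, let $\omega_x$ be a family containing the subfamily formed by $u_y$, $y>x$, and $u'_y$, $y<x$. Then $(u_x,u'_x)$ is regular for $\omega_x$ for all but $Cn\nu^2=O(W/\log W)$ values of $x$.
\end{lemma}

\begin{proof}
By symmetry it suffices to bound the set $X$ of irregular indices with $s(u_x)\ge s(u'_x)$. All indices below belong to $X$. For each of them, $\omega_x$ has at most $\nu$ scales $\ge s(u'_x)$.

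We claim that $s(u_y)$ takes at most $(\nu+1)^2$ values. Let $x$ minimise $s(u'_x)$. Then $s(u_y)$ takes at most $\nu$ values for $y>x$, and $s(u'_y)$ takes at most $\nu$ values for $y<x$. Group the indices $y<x$ by the value of $s(u'_y)$. If $y_1$ is the first index of a group, then looking at $\omega_{y_1}$ shows that $s(u_y)$ takes at most $\nu+1$ values in that group. The claim follows.

Thus $X$ splits into $C\nu^2$ classes in each of which, for some $a>0$, we have $a\le|u_y|\le3a$ and $|u'_y|\le3a$, and the directions of the $u_y$ lie in an arc of length $\pi/4$. Suppose that a class has more than $3n$ elements. Let $Y$ consist of its last $2n$ elements and $Y'$ of the others. Rotate the plane so that a median of the directions of $u_y$, $y\in Y$, is horizontal. Let $h_y$ be the smaller of the distances of $u_y$ and $u'_y$ from the horizontal axis, and let $x$ minimise $h_x$ on $Y'$.

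The family $\omega_x$ contains $n$ vectors of length at least $a$ with angle in $[0,\pi/4]$, and $n$ such vectors with angle in $[-\pi/4,0]$. Each $y\in Y'\setminus\{x\}$ contributes to $\omega_x$ a vector of length at most $3a$ at distance at least $h_x$ from the axis. Hence, for $e=(e',e'')$,
\[
q(e)\ge a|e'|/\sqrt2,\qquad q(e)\ge h_x|e''|-3a|e'|.
\]
The first bound gives $r_1\ge a/\sqrt2$, so $u_x,u'_x\in\Omega_1$. Together they give $3a|e'|+h_x|e''|\le10q(e)$, so one of $u_x,u'_x$ lies in $10\mathcal K\subset\Omega_2$. Thus $x$ is regular, a contradiction.
\end{proof}

\section{Mixed differences}\label{s:diff}

Let $I$ be an interval of $N\ge2W$ sites, and let $\partial I$ be the union of its first and last blocks. Let $\Sigma$ be the direct sum of two complex symmetric matrices on these blocks, with $\Im\Sigma\ge0$, and put $M=H_{II}-Z-\Sigma$. Given levels $\eta_x\in[1/W,1]$, write
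\[
\Delta_S=\prod_{x\in S}\Delta[\eta_x\one_{\{x\}}].
\]
For a set $D$ of sites, $\langle\cdot\rangle_D$ denotes the average over the entries with both indices in $I\setminus D$, all other entries being fixed.

\begin{prop}\label{p:diff}
Let $|z_x|\le R$ and $W\ge W_0(R)$. If $S\subset I\setminus\partial I$ and $w\in\mathbb C^I$ is supported in a block, then
\begin{multline*}
\big|\langle\Delta_S\,w^TM^{-1}w\rangle_D\big|\le(\log W)^{4N}\,W^{2|D|}\prod_{x\in S}\eta_x^{1/4}\\
\times\det(1+|\Sigma|)\prod_{x\in\partial I}(\Im z_x)^{-1/2}\,\sum_x\frac{|w_x|^2}{\Im z_x}.
\end{multline*}
\end{prop}

\begin{proof}
Let $I=\{1,\dots,N\}$. We also fix the entries $H_{x,x+W}$, and call the entries which are still averaged \emph{free}. With $\phi_x\in\mathbb R^2$ and Grassmann generators $\bar\chi_x,\chi_x$,
\begin{equation}\label{eq:susy}
w^TM^{-1}w=\frac i{2\sigma}\int\sum_{x,y}w_xw_y\,\phi_x\cdot\phi_y\;e^{-i\mathcal A}\prod_x\frac{d\phi_x\,d\bar\chi_x\,d\chi_x}{2\pi\sigma},
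\end{equation}
where $\mathcal A=\sum M_{xy}\big(\phi_x\cdot\phi_y/(2\sigma)+\bar\chi_x\chi_y\big)$. Indeed, the Grassmann integral equals $\det(iM)$ and normalises the Gaussian one.

Declare the monomials of the Grassmann algebra to be orthonormal. Then the Grassmann integral is a functional of norm one, and multiplication by $\sum c_y\chi_y$ has norm $\|c\|$. We factorise the integrand and bound the factors as multiplication operators.

\emph{Rows.} The entries $H_{xy}$, $x<y<x+W$, contribute
\[
\Big(1-i\bar\chi_x\sum_yH_{xy}\chi_y\Big)\Big(1-i\sum_yH_{xy}\bar\chi_y\chi_x\Big)\exp\Big(-i\sum_y\frac{H_{xy}}\sigma\theta_y\Big),
\]
where $\theta_y=\phi_x\cdot\phi_y$. A matrix element of the Grassmann part between unit vectors is a polynomial $f$ of degree at most two in the free signs, with $|f|\le4$. Expand $f$ in Walsh functions. By Cauchy--Schwarz, the average over the free signs is bounded by
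\[
\sum_{|Y|\le2}|\hat f(Y)|\prod_{y\in Y}|\sin\theta_y|\prod_{y\notin Y}|\cos\theta_y|\le8\prod_y\Big(1-\frac{\sin^2\theta_y}2\Big)^{1/2},
\]
where $y$ runs over the free entries. So the averaged row is $\exp(-\frac14\sum_y\sin^2\theta_y)$ times an operator of norm at most $8$.

\emph{Differences.} Each $x\in S$ inserts the factor $1-e^{-\eta_x(|\phi_x|^2/(2\sigma)+\bar\chi_x\chi_x)}$. Its norm is at most $2d_x(\phi_x)$, where $d_x$ is the function of Lemma~\ref{l:step} with $\eta=\eta_x$. For $x\notin S$ we put $\eta_x=1$ in this proof, so that $d_x=1$.

\emph{Other factors.} By the singular value decomposition, the two factors containing $\Sigma$ have norms with product at most $\det(1+|\Sigma|)$. The Grassmann factors containing $z_x$ and $H_{x,x+W}$ have norms at most $1+R$ and $4$. Split the damping $\prod_xe^{-\Im z_x|\phi_x|^2/(2\sigma)}$ into two equal factors. One of them bounds the prefactor in (\ref{eq:susy}) by $\sum|w_x|^2/\Im z_x$. The other provides $L^2$ functions on the first and last blocks, whose norms have product $(2\pi\sigma)^W\prod_{\partial I}(\Im z_x)^{-1/2}$.

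Each of the factors listed so far depends on the variables of a single block. What is left are the kernels $e^{\pm i\phi_x\cdot\phi_{x+W}}$. We integrate over $\phi_1,\dots,\phi_{N-W}$ in this order. \emph{Step} $x$ is then a Fourier transform in one variable, which takes a function of $\phi_x,\dots,\phi_{x+W-1}$ to a function of $\phi_{x+1},\dots,\phi_{x+W}$. The other factors act between the steps as multiplication operators. After the normalisations are collected, each step is left with a factor $\sigma^{-1}$.

Call step $x$ free if $x,x+W\notin D$. For such $x$ let
\[
\omega_x=(\phi_y:\ x<y<x+W,\ y\notin D),
\]
and let $b_x$ be the associated function. A free entry $(x,y)$, $x<y$, has the weight $\exp(-\frac14\sin^2(\phi_x\cdot\phi_y))$. Give its square root to step $x$ and to step $y-W$, whenever these are free steps. Every free step then becomes $b_x\mathcal Fb_xd_x$, acting on one variable with $\omega_x$ as a parameter.

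Split the integral according to the cells, relative to $\omega_x$, of $\phi_x$ and $\phi_{x+W}$ at all free steps. This gives at most $64^N$ terms, and the indicators are again functions of single blocks. Lemma~\ref{l:comb} applies to the free steps among any $W$ consecutive ones, with $u_x=\phi_x$ and $u'_x=\phi_{x+W}$. So a non-zero term has at most $CN/\log W$ irregular free steps.

By Lemma~\ref{l:step}, applied for each value of the parameters, a regular step has norm at most $C\sigma\eta_x^{1/4}\log^3W$. Each of the other steps, of which there are at most $2|D|+CN/\log W$, has norm at most $1\le W\sigma\eta_x^{1/4}$. The product of these bounds gives the proposition, the factor $C(R)^N$ being absorbed in $(\log W)^N$.
\end{proof}

\section{Continuation across the real axis}\label{s:cont}

For $R,\tau\ge1$, let $\mathcal Z(R,\tau)$ be the set of potentials with $|z_x|\le R$ and $\Im z_0\ge1/\tau$. On this set $|G_{00}|\le\tau$. Note that $\Im z_x$ may be arbitrarily small for $x\ne0$.

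\begin{prop}\label{p:cont}
There is an absolute constant $c_1\in(0,1)$ such that the following holds for $0<\alpha<1$ and $W\ge W_0(R,\alpha)$. Assume that
\[
\text{\rm(a)}\ \ L=W,\ r=W^{-\alpha},\qquad\text{or}\qquad\text{\rm(b)}\ \ L\ge W,\ r=e^{-\alpha L}.
\]
For $Z\in\mathcal Z(R,\tau)$ and an interval $J$ of at most $W$ sites, there is a function $f$, analytic in $|\zeta|\le r$, such that $|f|\le\tau e^L$ and
\[
|g(Z+\zeta\one_J)-f(\zeta)|\le\tau e^{-c_1L}\qquad(|\zeta|\le r,\ \Im\zeta\ge0).
\]
\end{prop}

In the proof, each site either receives an imaginary part or is differenced. Dense sets of differenced sites are handled by Proposition~\ref{p:diff}, and sparse ones by the next two lemmas. Put
\[
\beta(\psi)^2=\sum_x\Im z_x|\psi_x|^2+\|(H-Z)\psi\|^2.
\]
For $B\ge1$, a finite set $U$ is \emph{$B$-controlled} if $\|\psi\|_U^2\le B\beta(\psi)^2$ for all $\psi\in\ell^2$.

\begin{lemma}\label{l:ctrl}
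If $Z\in\mathcal Z(R,\tau)$ and $U$ is $B$-controlled, then $G_{00}^{Z+\zeta\one_U}$ extends analytically to $|\zeta|\le1/(4B)$, and is bounded there by $3\tau$.
\end{lemma}

\begin{proof}
The function is rational in $\zeta$. For all but finitely many $\zeta$ we can solve $(H-Z-\zeta\one_U)\psi=\delta_0$, and then
\[
\sum\Im z_x|\psi_x|^2\le|\psi_0|+|\zeta|\|\psi\|_U^2,\qquad\|(H-Z)\psi\|^2\le2+2|\zeta|^2\|\psi\|_U^2.
\]
Hence $\|\psi\|_U^2\le2B(|\psi_0|+2)$, and so $|\psi_0|^2/\tau\le\frac32|\psi_0|+1$.
\end{proof}

For a block $J$, let $J^+$ be its union with the two adjacent blocks.

\begin{lemma}\label{l:good}
There are absolute constants $c_0\in(0,1)$ and $C_0$ such that, if $|S\cap J^+|\le c_0W$, then with probability at least $1-e^{-c_0W}$
\begin{equation}\label{eq:good}
\|\psi\|_J\le C_0\|H\psi\|_{J\setminus S}\quad\text{for all $\psi$ supported in $S$.}
\end{equation}
\end{lemma}

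\begin{proof}
We use the net argument for tall matrices (cf.\ \cite{LPRT}). It suffices to consider real $\psi$. The matrix $X=H_{J\setminus S,J\cap S}$ has independent entries $\pm\sigma$. It is independent of the span $\mathcal U$ of the columns of $H_{J\setminus S,S\setminus J}$, and $\dim\mathcal U\le c_0W$. Fix a unit vector $v$ and $u\in\mathcal U$. By the Paley--Zygmund inequality, the coordinates of $Xv-u$ independently exceed $\sigma/2$ in modulus with probability at least $c$. So $\|Xv-u\|\ge c'$ with probability $1-e^{-c'W}$. Also $\|X\|\le C$ with probability $1-e^{-W}$, and then only $\|u\|\le2C$ matters. A sufficiently fine net of such pairs $(v,u)$ has $e^{Cc_0W}$ elements. For small $c_0$ the union bound completes the proof.
\end{proof}

Call $J$ \emph{good} for $S$ if (\ref{eq:good}) holds. This event depends only on the entries between $J\setminus S$ and $S\cap J^+$. Apply (\ref{eq:good}) to $\psi\one_S$, and use $H(\psi\one_S)=(H-Z)\psi+Z\psi-H(\psi\one_{S^c})$. We find that if $J$ is good and $\Im z_x\ge\eta$ on $J^+\setminus S$, where $\eta\le1$, then $J$ is $B$-controlled with
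\begin{equation}\label{eq:B}
B=C\big(R+\|H_{J^+J^+}\|\big)^2/\eta.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:cont}]
Put $c_1=c_0/20$. We choose $\gamma_0$ small in terms of $\alpha$, then $\gamma$ small in terms of $\gamma_0$, and then a large integer $\lambda$.

\emph{The expansion.} Let $\Lambda_p$, $p\ge0$, be concentric intervals of $N_p=8W\lceil L/W\rceil\lambda^p$ sites, such that $J$ lies in a block adjacent to their centre. Let $X_0=\Lambda_0$ and $X_p=\Lambda_p\setminus\Lambda_{p-1}$. Take the levels $\eta_x=W^{-\alpha/2}$ on $X_0$ and $\eta_x=W^{-\gamma}$ elsewhere. Let $T_U$ be the operator which adds $i\eta_x$ to $z_x$ for all $x\in U$. Then
\[
1=\sum_{S_p\subset X_p}\Delta_{S_p}T_{X_p\setminus S_p}=\mathcal S_p+\mathcal D_p.
\]
Here $\mathcal S_p$ collects the \emph{sparse} sets, those with $|S_p|\le\gamma_pN_p$, where $\gamma_p=\gamma$ for $p\ge1$. Iterating,
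\begin{equation}\label{eq:stop}
g=\mathcal S_0g+\sum_{p=1}^{\bar p}\mathcal D_0\cdots\mathcal D_{p-1}\mathcal S_pg+\mathcal D_0\cdots\mathcal D_{\bar p}\,g.
\end{equation}
We evaluate this at $Z+\zeta\one_J$ with $\Im\zeta\ge0$. When all the differences are expanded, $\mathcal D_p$ has at most $3^{|X_p|}$ terms and $\mathcal S_p$ has at most $(2e/\gamma_p)^{\gamma_pN_p}\le e^{c_1N_p/4}$.

By Proposition~\ref{p:diff} with $I=\Lambda_{\bar p+1}$, $S=S_{\bar p}$, and $\Sigma$ given by the Schur complement, the last term of (\ref{eq:stop}) is at most
\[
C(Z,W)\,3^{N_{\bar p}}(\log W)^{4\lambda N_{\bar p}}\,W^{-\gamma^2N_{\bar p}/4}.
\]
It therefore tends to zero as $\bar p\to\infty$.

Fix a sparse set $S_p$, and cut each of the two halves of $X_p$ into quadruples of consecutive blocks. Call a quadruple good if it contains at most $100\gamma_pW$ points of $S_p$ and its two middle blocks are good for $S_p$. In each half at least $N_p/(14W)$ quadruples satisfy the first condition. By Lemma~\ref{l:good} and independence,
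\begin{equation}\label{eq:quad}
\mathbb P\{\text{both halves of $X_p$ contain a good quadruple}\}\ge1-e^{-c_1N_p}.
\end{equation}

\emph{The main term.} $\mathcal S_0g$ is a sum of at most $e^{c_1N_0/4}$ terms $\pm g(Z'+\zeta\one_J)$, where $\Im z'_x\ge W^{-\alpha/2}$ on $\Lambda_0\setminus S_0$. We claim that for each $Z'$ the set $J$ is $(4r)^{-1}$-controlled with probability at least $1-e^{-c_1N_0}$.

In case (a), $|S_0|\le8\gamma_0W$, and the claim follows from Lemma~\ref{l:good}, (\ref{eq:norm}) and (\ref{eq:B}).

In case (b), start from a good quadruple. On its middle blocks, and on $\Lambda_0\setminus S_0$, we have $|\psi_x|\le W^2\beta(\psi)$. Move block by block towards $J$, say to the right. Suppose that $a\ge W^2\beta(\psi)$ bounds $|\psi|$ on the two blocks preceding a block $J'$. For $x\in S_0\cap J'$, row $x-W$ of $(H-Z')\psi$ gives
\[
|\psi_x|\le CWa+\sum_{y\in S_0\cap J',\ y<x}|\psi_y|.
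\]
Hence $|\psi|\le CW2^{|S_0\cap J'|}a$ on $J'$. It follows that $J$ is $B$-controlled with
\[
4B\le W^{CN_0/W}4^{|S_0|}\le e^{2\gamma_0N_0}\le e^{\alpha L},
\]
which proves the claim.

Define $f$ by restricting each expectation in $\mathcal S_0g$ to the corresponding event. By Lemma~\ref{l:ctrl}, $f$ is analytic and $|f|\le3\tau e^{c_1N_0/4}\le\tau e^L$. Moreover $|\mathcal S_0g-f|\le\tau e^{-3c_1N_0/4}$.

\emph{The terms with $p\ge1$.} Expand all the differences except $\Delta_{S_{p-1}}$. We obtain terms $\pm\Delta_{S_{p-1}}g(Z')$. Their number, counted with the weights $2^{|S_{p-1}|}$, is at most $3^{N_{p-1}}e^{c_1N_p/4}\le e^{c_1N_p/2}$. So the complements of the events (\ref{eq:quad}) contribute at most $\tau e^{-c_1N_p/2}$ in total.

Consider one term on the event (\ref{eq:quad}), and split the event according to the outermost good quadruples $Q_-,Q_+$. There are at most $N_p^2$ possibilities. Let $I$ be the interval between the centres of $Q_-$ and $Q_+$, and put
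\[
D=S_p\cap(Q_-\cup Q_+),\qquad |D|\le200\gamma W.
\]
The event that these are the outermost good quadruples does not depend on the entries averaged in $\langle\cdot\rangle_D$. We condition on all the other entries.

Let $U$ be the part of $D$ in the four middle blocks. By (\ref{eq:B}), $U$ is $W^2$-controlled, whatever the averaged entries are. By Lemma~\ref{l:ctrl}, the function
\[
h(\xi)=\big\langle\Delta_{S_{p-1}}G_{00}^{Z'+\xi\one_U}\big\rangle_D
\]
is analytic in $|\xi|\le W^{-3}$, and $|h|\le3\tau2^{N_p}$.

We estimate $h$ on the third of the boundary circle where $\Im\xi\ge W^{-3}/2$. Let $G'$ be the resolvent of the restriction of $H-Z'-\xi\one_U$ to $I^c$, and let $Y$ be the union of the two blocks adjacent to $I$. By the Schur complement formula, $G_{II}=M^{-1}$ with $\Sigma=H_{IY}G'_{YY}H_{YI}$. Here $\|H_{IY}\|_{HS}^2\le W$. By (\ref{eq:ward}), $\|G'_{YY}\|\le2W^3$, and the compression of $G'$ to $Y\setminus D$ has norm at most $W^\gamma$. Thus $\Sigma=\Sigma'+\Sigma''$, where $\Sigma'$ has trace norm at most $W^{1+\gamma}$, while $\Sigma''$ has rank at most $2|D|$ and norm at most $W^5$. Consequently
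\[
\det(1+|\Sigma|)\le\det(1+|\Sigma'|)\det(1+|\Sigma''|)\le W^{C\gamma W}.
\]
The product over $\partial I$ in Proposition~\ref{p:diff} obeys the same bound.

If $0\in I$, take $w=\delta_0$. Otherwise $G_{00}=G'_{00}+w^TM^{-1}w$, where $w=H_{IY}G'_{Y0}$ is supported in one end block of $I$, and $\Delta_{S_{p-1}}$ annihilates $G'_{00}$. In both cases, by (\ref{eq:ward}), the sum containing $w$ in Proposition~\ref{p:diff} is at most $W^8\tau$. So on the arc
\[
|h|\le\tau(\log W)^{4N_p}W^{C\gamma W}\times
\begin{cases}W^{-\alpha\gamma_0N_0/8},&p=1,\\ W^{-\gamma^2N_{p-1}/4},&p\ge2,\end{cases}
\]
with an absolute constant $C$. Choose $2C\gamma\le\alpha\gamma_0$ and $\lambda\gamma\ge C$. The right-hand side is then at most $\tau W^{-cN_p}$, where $c=c(\alpha)>0$. Since $\log|h|$ is subharmonic,
\[
|h(0)|\le3\tau2^{N_p}W^{-cN_p/3}\le\tau N_p^{-2}e^{-c_1N_p}.
\]
The $p$-th term of (\ref{eq:stop}) is therefore at most $2\tau e^{-c_1N_p/2}$. We sum over $p$ and use $N_0\ge8L$.
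\end{proof}

\begin{lemma}\label{l:small}
Let $Z$ be a potential with $|z_x|\le R$, and let $W\ge W_0(R,\alpha,k)$.
\begin{enumerate}
\item Let $Z\in\mathcal Z(R,\tau)$, let $L,r$ be as in Proposition~\ref{p:cont}, and let $J_1,\dots,J_k$ be intervals of at most $W$ sites. Then, for $s>0$,
\[
|\Delta[s\one_{J_1}]\cdots\Delta[s\one_{J_k}]g(Z)|\le C_k\tau\big\{(sL/r)^k+e^{-c_1L}\big\}.
\]
\item $|\Delta[t\one_{\{0\}}]g(Z)|\le CW^4t^{3/4}$ for $0<t\le1$.
\item $\Delta[\eta_-\one_\Lambda]^kg(Z)=O(W^{-K})$ if $k$ is large enough in terms of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. We may assume $s\le r/L$, and argue by induction on $k$. Let $u$ be the result of applying $k-1$ differences to $g$, and let $B$ be the asserted bound for $u$ on $\mathcal Z(R+1,\tau)$. By Proposition~\ref{p:cont}, $u(Z+\zeta\one_{J_k})=f(\zeta)+O_k(\tau e^{-c_1L})$ on the upper half-disc. Here $|f|\le C_kB$ on that half-disc, and $|f|\le C_kBe^{2L}$ on the whole disc. By the two-constants theorem, $|f|\le C'_kB$ for $|\zeta|\le2r/L$. Cauchy's estimate gives $|f(is)-f(0)|\le C'_kBsL/r$.

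2. Let $\varphi(s)=g(Z+is\one_{\{0\}})$. For $s\le1$, use item 1 with $k=2$, $\tau=1/s$, $\alpha=c_1/20$ and $L=\max(W,2c_1^{-1}\log\tau)$, choosing case (a) when $L=W$. Then $L/r\le CW^2\tau^{1/8}$. So the second differences of $\varphi$ at $(s,2s,3s)$ and at $(2s,3s,4s)$ are $O(W^4s^{3/4})$. Thus $d(s)=\varphi(2s)-\varphi(s)$ satisfies $d(s)=\frac12d(2s)+O(W^4s^{3/4})$. Iteration gives $d(s)=O(W^4s^{3/4})$, and we sum over $s=2^{-j}t$.

3. By item 2, we may replace $Z$ by $Z+it\one_{\{0\}}$ with $t=W^{-2K-8}$. Cut $\Lambda$ into at most $3W$ intervals of at most $W$ sites, and telescope each difference accordingly. Item 1, in case (a) with $\alpha=\delta$, gives the bound $C_kt^{-1}W^k(W^{-(1+\delta)k}+e^{-c_1W})$.
\end{proof}

\section{Perturbation theory above the scale $W^{-2}$}\label{s:exp}

Let $m(z)$ be the Stieltjes transform of the semicircle law on $[-2,2]$, so that $z=-m-1/m$. This section is devoted to the following statement.

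\begin{prop}\label{p:exp}
There are functions $m_0=m,m_1,\dots$, analytic in a neighbourhood of $\{|\Re z|<2,\ \Im z\ge0\}$ and at infinity, such that
\begin{equation}\label{eq:exp}
g(z)=\sum_{j<K}m_j(z)W^{-j}+O(W^{-K})
\end{equation}
uniformly for $|\Re z|\le2-\kappa$ and $\Im z\ge\eta_+$.
\end{prop}

Let $P_{xy}=\langle H_{xy}^2\rangle$. Fix a large constant $C_1$ and a small $\kappa'>0$, and continue $m$ analytically to
\[
\mathcal O=\{|\Re z|<2-\kappa/2,\ -\kappa'<\Im z<C_1\}.
\]
By Fourier transform, the spectrum of $P$ lies in $[-1/2,1]$. On $\mathcal O$, the function $m^{-2}$ stays away from this interval. The Combes--Thomas estimate, applied to the middle factor in $P(1-m^2P)^{-1}=P+m^2P(1-m^2P)^{-1}P$, gives
\begin{equation}\label{eq:kernel}
\big|\big(P(1-m^2P)^{-1}\big)_{xy}\big|\le CW^{-1}e^{-c|x-y|/W},\qquad z\in\mathcal O.
\end{equation}

Let $H^\circ$ be the analogue of $H$ on $\mathbb Z/N\mathbb Z$. We use the entrywise local law of Erd\H os and Riabov \cite{ER} in the following special case. \emph{Fix $\xi,K>0$, and let $W^{1+\xi}\le N\le W^{2-\xi}$. Uniformly for $z\in\mathcal O$ with $\eta=\Im z\ge(W/N)^2$, w.o.p.}
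\begin{equation}\label{eq:ER}
\big|(H^\circ-z)^{-1}_{xy}-m\delta_{xy}\big|\le\frac{W^\xi}{(W\sqrt\eta)^{1/2}}\Big(1+\frac{\sqrt\eta\,|x-y|}W\Big)^{-K}.
\end{equation}
Here $|x-y|$ is the distance on the ring. Apart from normalisation, \cite{ER} requires of the variance profile decay and regularity bounds for $wP(1-wP)^{-1}$ with $w=m^2$ and $w=|m|^2$. Our profile is translation invariant and compactly supported, and these bounds hold with any polynomial rate of decay. For $w=m^2$ this is (\ref{eq:kernel}); for $w=|m|^2$ one sums the usual Gaussian bounds for $P^k$ and its increments.

\begin{lemma}\label{l:local}
Let $z\in\mathcal O$ with $\Im z\ge\eta_+$, and let the potential $Z$ equal $z$ within distance $W^2/10$ from $x$. Then w.o.p.\ $|G^Z_{xy}-m(z)\delta_{xy}|\le W^{-\delta/5}$ for all $y$ with $\Im z_y\ge W^{-3}$. If $x=0$, then $g(Z)=g(z)+O(W^{-K})$ for every $K$.
\end{lemma}

\begin{proof}
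Take $N=\lfloor W^{2-\delta/4}\rfloor$, and couple $H^\circ$ with $H$ on the interval of $N$ sites centred at $x$. Let $\psi$ be $(H^\circ-z)^{-1}\delta_x$, cut off at distance $N/4$ from $x$. Since $W/\sqrt{\Im z}\le W^{2-\delta/2}$, (\ref{eq:ER}) gives $(H-Z)\psi=\delta_x+f$, where $\|f\|\le W^{-K-3}$ w.o.p.\ and $f$ is supported where $Z=z$. By (\ref{eq:ward}), $|G^Z_{xy}-\psi_y|\le W^{-K}$. Both assertions follow, since the same $\psi$ serves for the constant potential $z$.
\end{proof}

\begin{lemma}\label{l:hier}
For every $K$ there are functions $f_W$, analytic in $\mathcal O$ and bounded uniformly in $W$, such that $g=f_W+O(W^{-K})$ on $\mathcal O\cap\{\Im z\ge\eta_+\}$.
\end{lemma}

\begin{proof}
We use the cumulant expansion, as in \cite{KKP}. Put $\mathring G=G-m$. A \emph{moment} of degree $p$ is an expression
\[
u(x_1,\dots,x_{2p})=\big\langle\mathring G_{x_1x_2}\cdots\mathring G_{x_{2p-1}x_{2p}}\big\rangle.
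\]
By Lemma~\ref{l:local} it is $O(W^{-p\delta/5})$. A \emph{combination} is a linear combination of moments of bounded degree whose coefficients are analytic in $\mathcal O$, with the sum of their sup norms bounded uniformly in $W$ and in the indices. Fix $p\ge1$. Write $\simeq$ for equality up to a combination of moments of degree greater than $p$, plus $W^{-1}$ times a combination, plus $O(W^{-K})$. We claim that $u\simeq0$.

In the first factor, substitute $\mathring G_{xy}=-m\sum_aH_{xa}G_{ay}-m^2G_{xy}$. By Taylor's formula, for an entry $H_e$ and a smooth function $F$,
\[
\langle H_eF\rangle=\sigma^2\langle\partial_eF\rangle+\sum_{l=1}^Kc_l\sigma^{2l+2}\langle\partial_e^{2l+1}F\rangle+O\big(\sigma^{2K+4}\langle\sup|\partial_e^{2K+3}F|\rangle\big),
\]
with numerical coefficients $c_l$ and the supremum over $H_e\in[-\sigma,\sigma]$. Also $\partial_{xa}G_{vw}=-G_{vx}G_{aw}-G_{va}G_{xw}$. When $H_e$ varies, the resolvent entries involved remain $O(1)$ w.o.p., and are always at most $W^2$. So only the terms with the first derivative matter modulo $\simeq$.

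In these terms substitute $G=\mathring G+m$. The term $-m^2G_{xy}$ cancels, and a Kronecker symbol involving $a$ yields a factor $1/W$. Collecting the remaining terms of degree $p$, we obtain
\begin{equation}\label{eq:loop}
u(x_1,\dots,x_{2p})\simeq m^2\sum_{j\ge2}\delta_{x_1x_j}(P\varphi_j)(x_1),
\end{equation}
where $\varphi_j(a)$ is the moment with both $x_1$ and $x_j$ replaced by $a$. Now apply (\ref{eq:loop}) to $\varphi_j(a)$. It shows that $((1-m^2P)\varphi_j)(a)\simeq0$, except for at most $2p$ values of $a$, at which a combination has to be added. Applying the kernel (\ref{eq:kernel}) gives $P\varphi_j\simeq0$, and the claim follows.

Iterate the claim, starting from $\langle\mathring G_{00}\rangle$. Each substitution raises the degree or gains a factor $1/W$. Discard a term when its degree exceeds $5K/\delta$ or when it carries $W^{-K}$. After boundedly many rounds only moments of degree zero remain.
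\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:exp}]
We first take $\Im z\ge C_1/2$. The moment $\mu_k=\langle(H^k)_{00}\rangle$ is $(2W)^{-k/2}$ times the number of closed walks of length $k$ from $0$ which use every edge an even number of times. The graph of such a walk has at most $k/2$ vertices besides the root. The number of maps of a connected rooted graph to $\mathbb Z$ with the root at $0$ and all edges of length at most $W$ is a polynomial in $W$. This follows from Ehrhart's theorem, since the constraints are totally unimodular. By inclusion--exclusion the same holds for injective maps. Hence $\mu_k=\pi_k(1/W)$ for a polynomial $\pi_k$ of degree at most $k/2$.

By (\ref{eq:norm}), $|\pi_k(1/W)|\le C^k$ for $W\ge k^2$. As in \cite{CGTH}, we apply Markov's inequality: on $[0,k^{-2}]$ it gives $\|\pi_k'\|\le\frac12k^4\|\pi_k\|$, and the points $1/W$ are $k^{-4}$-dense there. Thus $\|\pi_k^{(j)}\|\le2k^{4j}C^k$. Expand $g$ in powers of $1/z$ up to an even order close to $\sqrt W$, and apply Taylor's formula to each $\pi_k$. This proves (\ref{eq:exp}) for $\Im z\ge C_1/2$, with $m_j$ analytic at infinity. By Lemma~\ref{l:local}, $m_0=m$.

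Fix a closed disc in $\mathcal O\cap\{\Im z>C_1/2\}$, and a domain $\mathcal O'\Subset\mathcal O$ containing it. By the two-constants theorem there is $\theta>0$ such that an analytic function bounded by $1$ on $\mathcal O$ and by $t\le1$ on the disc is bounded by $t^\theta$ on $\mathcal O'$.

Given $j$, take $K>j/\theta$, and choose $b_1,\dots,b_K$ with $\sum_lb_ll^{-j'}=\delta_{jj'}$ for $0\le j'<K$. The function $h_W=W^j\sum_lb_lf_{lW}$ is $O(W^j)$ on $\mathcal O$, and equals $m_j+O(W^{j-K})$ on the disc. Hence $h_{2W}-h_W=O(W^{j-\theta K})$ on $\mathcal O'$. So $h_W$ converges along powers of two, and $m_j$ continues analytically to $\mathcal O'$, hence to $\mathcal O$.

Finally, take $f_W$ from Lemma~\ref{l:hier} with a large $K'$ in place of $K$. The function $f_W-\sum_{j<K'}m_jW^{-j}$ is locally bounded in $\mathcal O$, uniformly in $W$, and is $O(W^{-K'})$ on the disc. By the two-constants theorem it is $O(W^{-K})$ on a given compact set once $K'$ is large enough. This proves (\ref{eq:exp}).
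\end{proof}

\section{Crossing the scale $W^{-2}$}\label{s:cross}

Let $\vartheta:\mathbb Z\to[0,1]$ equal $1$ on $\frac14\Lambda$, vanish outside $\frac12\Lambda$, and have Lipschitz constant $O(W^{-2})$.

\begin{prop}\label{p:cross}
Let $|E|\le2-\kappa$, $0<\epsilon\le\eta_+$ and $1\le j\le k$. Then
\[
\big|\Delta[\eta_+\vartheta^2]^k\,g(E+i\epsilon+ij\eta_-\one_\Lambda)\big|\le C(k,\kappa)\,W^{3-k/250}.
\]
\end{prop}

With a Gaussian diagonal, a shift of the energy can be absorbed in the diagonal entries, as in \cite{FZ}. Here we use instead an off-diagonal matrix $V$ which acts almost as the identity on states of energy close to $E$.

Let $\ell=2\lfloor W/2\rfloor$ and $N=4W\ell$. Couple $H^\circ$ with $H$ on an interval of $N$ sites centred at the origin, and cut this interval into intervals of $\ell$ sites. Let $A$ be the corresponding block-diagonal part of $H^\circ$, and let $\pi$ and $\pi'=1-\pi$ be the projections onto the even and odd sites. Consider
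\begin{align*}
V_2&=\pi A\pi'A\pi-\tfrac14\pi,& q_2(E)&=(E^2-1)/32,\\
V_3&=\pi A\pi'A\pi'A\pi,& q_3(E)&=(E^3-2E)/128.
\end{align*}
The polynomials have no common zero, so we can choose $l\in\{2,3\}$ with $|q_l(E)|\ge c$. Let $V$ be the off-diagonal part of $V_l/q_l(E)$.

The matrix $V$ is supported on pairs of even sites at distance less than $W$, and it depends only on entries of $H$ with an odd index. By hypercontractivity, all entries of $V_l$ are $O(W^{-1/2+\delta})$ w.o.p. By (\ref{eq:norm}), $\|H^\circ\|+\|A\|+\|V\|\le C$ w.o.p.

\begin{lemma}\label{l:V}
With $\theta=W^{-1/42}$, w.o.p.\ $\pm(V-1)\le C\theta+C\theta^{-5}(H^\circ-E)^2$.
\end{lemma}

\begin{proof}
We first prove the inequality in a free model. Let $a,b,\pi$ be free, where $a,b$ are semicircular of variance $1/2$ and $\pi$ is a projection of trace $1/2$. Let $h=a+b$, and let $v$ be $V_l$ with $a$ in place of $A$. Then $h$ is free from the algebra $\mathcal B$ generated by $a-b$ and $\pi$.

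Let $U_j$ be the orthonormal polynomials of the semicircle law. We compute $\tr(vU_j(h))$ by non-crossing pairings. Pairs inside $U_j(h)$ do not occur. Pairs inside $v$ cancel if $l=2$, and vanish if $l=3$ because $\pi\pi'=0$. So the trace is zero for $j\ne l$, and for $j=l$ the nested pairing gives $2^{-2l-1}$. Thus the conditional expectation of $v$ given $h$ is $q_l(h)$.

Consequently $v-q_l(h)$ is a finite sum of terms $f(h)\,w\,f'(h)$, where $f,f'$ are polynomials and $w$ is an alternating product of centred elements which begins and ends in $\mathcal B$. Let $\Pi$ be the spectral projection of $h$ onto $[E-\theta^2,E+\theta^2]$. In the free product Hilbert space, let $\Pi_{\mathcal B}$ project onto the reduced words which begin in $\mathcal B$. Then
\[
(1-\Pi_{\mathcal B})\,w\,(1-\Pi_{\mathcal B})=0,\qquad\Pi_{\mathcal B}\Pi\,\Pi_{\mathcal B}=(\tr\Pi)\,\Pi_{\mathcal B}.
\]
Hence $\|\Pi w\Pi\|\le2\|w\|\sqrt{\tr\Pi}\le C\theta$. So $y=v/q_l(E)-1$ satisfies $\|\Pi y\Pi\|\le C\theta$, and therefore
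\[
\pm y\le C\theta+C\theta^{-1}(1-\Pi)\le C\theta+C\theta^{-5}(h-E)^2.
\]
In other words, the polynomials $Q_\pm=(h-E)^2+\theta^6\mp C^{-1}\theta^5y$ in $a,b,\pi$ are non-negative. Their degrees and coefficients are bounded.

To return to matrices we use the following case of the spectrum theorems of Bandeira, Boedihardjo and van Handel \cite{BBH} and of Brailovskaya and van Handel \cite{BH}. \emph{Let $X=X_0+\sum\xi_eX_e$, where the $\xi_e$ are independent signs and the matrices are self-adjoint of dimension at most $W^C$. Suppose that $\|\sum X_e^2\|\le C$, and that the $X_e$ are Hilbert--Schmidt orthogonal with $\|X_e\|_{HS}\le CW^{-1/2}$. Then w.o.p.\ the spectrum of $X$ lies within $W^{-1/7}$ of that of $X_0\otimes1+\sum X_e\otimes s_e$, where the $s_e$ are free standard semicircular elements.}

Modify $H^\circ$ as follows: add independent diagonal entries $\pm\sigma$, delete the entries with $|x-y|>\ell$, divide those with $|x-y|=\ell$ by $\sqrt2$, and multiply the result by $\sqrt{W/\ell}$. Its block-diagonal part $\tilde A$ and the remainder $\tilde B$ differ from $A$ and $H^\circ-A$ by $O(W^{-1/2})$ in norm. In every row of $\tilde A$ or $\tilde B$, the variances in the columns of either parity add up to $1/4$. By the formula for moments in terms of non-crossing pairings, the free model of $(\tilde A,\tilde B,\pi)$ therefore has the same joint distribution as $(a,b,\pi)$. Since the traces are faithful, spectra of polynomials agree as well.

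The linearisation trick \cite{An} represents $Q_\pm-t$, for bounded real $t$, as a Schur complement in a self-adjoint matrix $\mathcal L_t$ of bounded size which is affine in the three variables. For bounded arguments,
\[
\|(Q_\pm-t)^{-1}\|\le\|\mathcal L_t^{-1}\|\le C\big(1+\|(Q_\pm-t)^{-1}\|\big).
\]
If $t\le-C'W^{-1/7}$, the spectrum of the free $\mathcal L_t$ is at distance at least $2W^{-1/7}$ from zero. Hence w.o.p.\ $t$ is at distance at least $W^{-1/7}$ from the spectrum of $Q_\pm(\tilde A,\tilde B,\pi)$. These matrices have bounded norm w.o.p., so a net of values of $t$ gives $Q_\pm(\tilde A,\tilde B,\pi)\ge-C'\theta^6$. Undoing the modification and deleting the diagonal of $V_l$ cost $O(W^{-1/2+\delta})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cross}]
Let $G$ be the resolvent for the potential
\[
Z_s=E+i\epsilon+ij\eta_-\one_\Lambda+is\vartheta^2,\qquad0\le s\le k\eta_+.
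\]
It suffices to bound $\eta_+^k\partial_s^k\langle G_{00}\rangle$. Since $\|G_{\Lambda\Lambda}\|\le1/\eta_-$, all the quantities below are bounded by powers of $W$, and events of overwhelming probability may be assumed to hold.

Let $G'$ be the resolvent for the potential which equals $E+i\eta_+$ on $\Lambda$ and $Z_s$ elsewhere. For $x,y\in\frac12\Lambda$, Lemma~\ref{l:local} gives $|G'_{xy}|\le2$. The resolvent identity and (\ref{eq:ward}) give $|G_{xy}-G'_{xy}|\le C(|G_{xx}|\eta_+/\eta_-)^{1/2}$. Hence w.o.p.
\begin{equation}\label{eq:entries}
|G_{xy}|\le CW^{3\delta},\qquad x,y\in\tfrac12\Lambda.
\end{equation}
By a Neumann series, this persists if at most $k$ entries of $H$ in $\frac12\Lambda$ are moved within $[-\sigma,\sigma]$.

Put $\mathcal G=\vartheta G\vartheta$. We have $\|[H,\vartheta]\|\le CW^{-1/2}$ and
\[
(H^\circ-E)\mathcal G=\vartheta^2+\vartheta(Z_s-E)G\vartheta+[H,\vartheta]G\vartheta.
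\]
So $\|(H^\circ-E)\mathcal G\|\le CW^{-1/2}/\eta_-$, and the same holds for $\mathcal G^*$. Lemma~\ref{l:V} then yields
\begin{equation}\label{eq:gain}
\|\mathcal G(1-V)\mathcal G\|\le C\theta\eta_-^{-2}.
\end{equation}

Let $\mathcal M[X_1,\dots,X_k]$ be the sum of $(\mathcal GX_1\mathcal G\cdots X_k\mathcal G)_{00}$ over all orderings of the arguments. Then $\partial_s^kG_{00}=i^k\mathcal M[1,\dots,1]$. Substitute $1=V+(1-V)$ in each argument. If at least $k/2$ arguments equal $1-V$, then each ordering contains at least $k/4$ disjoint factors of the form (\ref{eq:gain}). Such a term is at most
\begin{equation}\label{eq:first}
C\theta^{k/4}\eta_-^{-k-1}\le CW^{2k+3+2\delta k-k/168}.
\end{equation}
The other terms are linear combinations of terms with $p\ge k/2$ arguments $V$ and $k-p$ arguments $1$. Up to sign, these equal
\begin{equation}\label{eq:parts}
\sum_{e_1,\dots,e_p}v_{e_1}\cdots v_{e_p}\,\partial_{e_1}\cdots\partial_{e_p}F,\qquad F=(k-p)!\,(\mathcal G^{k-p+1})_{00}.
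\end{equation}
Here $v_{\{x,y\}}=\vartheta_xV_{xy}\vartheta_y=O(W^{-1/2+\delta})$, and each $e_l$ runs over $O(W^3)$ pairs of even sites. By (\ref{eq:entries}), the derivatives of $F$ of order at most $3p$ are $O(W^{2(k-p)+3\delta(3k+1)})$.

Condition on the entries with an odd index. This fixes the $v_e$ and leaves the $H_e$ independent. Split (\ref{eq:parts}) according to the coincidences among the $e_l$. For each pair $e$ which occurs once, use the identity
\[
\langle\partial_e\Phi\rangle=\sigma^{-2}\langle H_e\Phi\rangle+\Big\langle\int_{-\sigma}^\sigma\frac{\sigma^2-t^2}{4\sigma}\,\partial_e^3\Phi\big|_{H_e=t}\,dt\Big\rangle.
\]
There are now three kinds of pairs.
\begin{itemize}
\item A pair of multiplicity $d\ge2$ contributes $\sum|v_e|^d\le CW^{(1+\delta)d}$.
\item A pair for which the integral is chosen contributes $\sigma^2\sum|v_e|\le CW^{3/2+\delta}$.
\item The remaining $d'$ pairs no longer act on $F$. For fixed values of the others, they produce the sum of $\prod\sigma^{-2}v_eH_e$ over distinct pairs. By orthogonality its $L^2$ norm is at most $C(\sigma^{-2}\sum v_e^2)^{d'/2}\le CW^{(3/2+\delta)d'}$.
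\end{itemize}
By Cauchy--Schwarz, the expectation of (\ref{eq:parts}) is at most
\[
CW^{(3/2+\delta)p+2(k-p)+3\delta(3k+1)}\le CW^{2k+1+10\delta k-k/4}.
\]
It remains to multiply this bound and (\ref{eq:first}) by $\eta_+^k=W^{-2k+\delta k}$.
\end{proof}

\section{Proof of Theorem}\label{s:pf}

\emph{Part 1.} Fix $W\ge W_0(R)$. Let $I\ni0$ be the union of two adjacent blocks, and put $g_s(z)=g(z+is\one_I)$. By items 1 and 2 of Lemma~\ref{l:small}, for $|z|\le R+1$ and $\Im z>0$,
\[
|g_s(z)-g(z)|\le CW^4t^{3/4}+Ct^{-1}\big(sLe^{L/2}+e^{-c_1L}\big)
\]
for all $0<t\le1$ and $L\ge W$. Choosing $t$, then $L$, then $s$, we see that $g_s\to g$ uniformly as $s\to0$. So it suffices to show that, for fixed $s>0$, $g_s(z)$ has a limit as $z$ tends to any real $E$.

For the potential $z+is\one_I$,
\[
G_{II}=(H_{II}-z-is-\Sigma_-\oplus\Sigma_+)^{-1},
\]
where $H_{II}$ and the Schur complement terms $\Sigma_\pm(z)$ are independent, and $\Im\Sigma_\pm\ge0$. Since $s>0$, this expression is continuous in $z$, $\Im z\ge0$, and in the Cayley transforms of $\Sigma_\pm$, on the closed unit ball. It therefore suffices to show that the law of the graph of $\Sigma_-(z)$, a Lagrangian subspace of $\mathbb C^{2W}$, converges as $z\to E$. The case of $\Sigma_+$ follows by reflection.

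Let $A$ be a diagonal $W\times W$ block of $H$, and $B$ the lower triangular block to its right. The law of $\Sigma_-$ is stationary under $\Sigma\mapsto B^T(A-z-\Sigma)^{-1}B$. On graphs this is the action of the symplectic matrix
\[
\mathcal T_z=\begin{pmatrix}B^{-1}(A-z)&-B^{-1}\\B^T&0\end{pmatrix}.
\]
Every limit point of the laws is stationary for $\mathcal T_E$. If the values of $\mathcal T_E$ generate a Zariski dense subgroup of $Sp(2W,\mathbb R)$, their action on the complex span of the Lagrangian Pl\"ucker vectors is strongly irreducible and, by \cite{GM}, proximal. The stationary measure on the corresponding projective space is then unique \cite[Chapter 4]{BQ}.

To check Zariski density, take two values $\mathcal T,\mathcal T'$ with the same $B$, and consider the unipotent matrices $\mathcal T^{-1}\mathcal T'$ and $\mathcal T'\mathcal T^{-1}$. They show that the Lie algebra of the Zariski closure contains
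\[
\begin{pmatrix}0&0\\X&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}0&B^{-1}XB^{-T}\\0&0\end{pmatrix}
\]
for every $B$ and every symmetric $X$ with zero diagonal. Let $E_{jk}$ be the matrix units. The span of the matrices $B^{-1}XB^{-T}$ is invariant under conjugation by diagonal sign matrices, and for $X=E_{jk}+E_{kj}$ the $(j,k)$ entry is non-zero because $B$ is triangular. So this span contains every $E_{jk}+E_{kj}$, $j\ne k$. For distinct $j,k,l$ we have $(E_{jk}+E_{kj})(E_{kl}+E_{lk})=E_{jl}$, so the commutators generate the block-diagonal copy of $\mathfrak{sl}_W$. This algebra acts irreducibly on symmetric matrices, and hence we obtain all of $\mathfrak{sp}(2W)$. Part 1 is proved.

\vspace{2mm}\noindent
\emph{Part 2.} By part 1, finitely many values of $W$ can be absorbed in the constant, so we may take $W$ large in terms of $K$ and $\kappa$. Let $z=E+i\epsilon$ with $|E|\le2-\kappa$. We have to prove (\ref{eq:exp}), and by Proposition~\ref{p:exp} we may assume $\epsilon\le\eta_+$.

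Take $k$ large in terms of $K$, and put $b_j=(-1)^{j-1}\binom kj$. Apply (\ref{eq:rich}) with item 3 of Lemma~\ref{l:small}, then (\ref{eq:rich}) with Proposition~\ref{p:cross}, and then Lemma~\ref{l:local}. This gives
\begin{align*}
g(z)&=\sum_{j=1}^kb_j\,g(z+ij\eta_-\one_\Lambda)+O(W^{-K})\\
&=\sum_{j,l=1}^kb_jb_l\,g(z+ij\eta_-\one_\Lambda+il\eta_+\vartheta^2)+O(W^{-K})\\
&=\sum_{j,l=1}^kb_jb_l\,g(z+ij\eta_-+il\eta_+)+O(W^{-K}).
\end{align*}
In the last line, Proposition~\ref{p:exp} allows us to replace $g$ by $F=\sum_{j<K}m_jW^{-j}$. This function is analytic and bounded in a neighbourhood of $[-2+\kappa,2-\kappa]$ which does not depend on $W$. By (\ref{eq:rich}) applied to $F$, the double sum equals $F(z)+O(\eta_+^k)$. Thus (\ref{eq:exp}) holds for every $\epsilon>0$.

Returning to the normalisation (\ref{eq:H}) and re-expanding in $1/W$ gives (\ref{eq:main}). The statement about $\rho$ follows by letting $\epsilon\to0$.\qed

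\section{Two remarks}\label{s:rem}

{\bf i.} The constant in (\ref{eq:main}) depends on $\kappa$. Near the edges $\pm1$ we prove that $\rho$ exists and is continuous, but not that it is bounded uniformly in $W$. The bulk assumption enters through (\ref{eq:kernel}) and the local law (\ref{eq:ER}).

\vspace{1mm}\noindent
{\bf ii.} The spectrum of $H$ has thin tails which extend to distance of order $\sqrt W$. We do not prove that $\rho$ exists throughout these tails, because the proof of Proposition~\ref{p:diff} loses a factor $1+|z_x|$ at every site. Small values of $W$ are not covered either.

\begin{thebibliography}{99}

\bibitem{An} G.~W.~Anderson, Convergence of the largest singular value of a polynomial in independent Wigner matrices, Ann.\ Probab.\ 41 (2013).

\bibitem{BBH} A.~S.~Bandeira, M.~T.~Boedihardjo, R.~van Handel, Matrix concentration inequalities and free probability, Invent.\ Math.\ 234 (2023).

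\bibitem{BQ} Y.~Benoist, J.-F.~Quint, Random walks on reductive groups, Springer, 2016.

\bibitem{BMP} L.~V.~Bogachev, S.~A.~Molchanov, L.~A.~Pastur, On the density of states of random band matrices, Mat.\ Zametki 50 (1991).

\bibitem{BI} E.~Bombieri, H.~Iwaniec, On the order of $\zeta(\frac12+it)$, Ann.\ Scuola Norm.\ Sup.\ Pisa 13 (1986).

\bibitem{Bo} J.~Bourgain, An application of group expansion to the Anderson--Bernoulli model, Geom.\ Funct.\ Anal.\ 24 (2014).

\bibitem{BH} T.~Brailovskaya, R.~van Handel, Universality and sharp matrix concentration inequalities, Geom.\ Funct.\ Anal.\ 34 (2024), arXiv:2201.05142.

\bibitem{CK} M.~Campanino, A.~Klein, A supersymmetric transfer matrix and differentiability of the density of states in the one-dimensional Anderson model, Commun.\ Math.\ Phys.\ 104 (1986).

\bibitem{CGTH} C.-F.~Chen, J.~Garza-Vargas, J.~A.~Tropp, R.~van Handel, A new approach to strong convergence, arXiv:2405.16026.

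\bibitem{DL} M.~Disertori, M.~Lager, Density of states for random band matrices in two dimensions, Ann.\ Henri Poincar\'e 18 (2017).

\bibitem{DLS} M.~Disertori, M.~Lohmann, S.~Sodin, The density of states of 1D random band matrices via a supersymmetric transfer operator, arXiv:1810.13150.

\bibitem{DPS} M.~Disertori, H.~Pinson, T.~Spencer, Density of states for random band matrices, Commun.\ Math.\ Phys.\ 232 (2002).

\bibitem{ER} L.~Erd\H os, V.~Riabov, The zigzag strategy for random band matrices, arXiv:2506.06441.

\bibitem{EYY} L.~Erd\H os, H.-T.~Yau, J.~Yin, Bulk universality for generalized Wigner matrices, arXiv:1001.3453.

\bibitem{FZ} J.~Fan, G.~Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.

\bibitem{GM} I.~Ya.~Goldsheid, G.~A.~Margulis, Lyapunov indices of a product of random matrices, Russian Math.\ Surveys 44 (1989).

\bibitem{Ha} G.~Hal\'asz, Estimates for the concentration function of combinatorial number theory and probability, Period.\ Math.\ Hungar.\ 8 (1977).

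\bibitem{KKP} A.~M.~Khorunzhy, B.~A.~Khoruzhenko, L.~A.~Pastur, Asymptotic properties of large random matrices with independent entries, J.\ Math.\ Phys.\ 37 (1996).

\bibitem{LPRT} A.~E.~Litvak, A.~Pajor, M.~Rudelson, N.~Tomczak-Jaegermann, Smallest singular value of random matrices and geometry of random polytopes, Adv.\ Math.\ 195 (2005).

\bibitem{SS} M.~Shcherbina, T.~Shcherbina, Transfer matrix approach to 1d random band matrices: density of states, J.\ Stat.\ Phys.\ 164 (2016).

\bibitem{SVW} C.~Shubin, R.~Vakilian, T.~Wolff, Some harmonic analysis questions suggested by Anderson--Bernoulli models, Geom.\ Funct.\ Anal.\ 8 (1998).

\bibitem{S} S.~Sodin, An estimate for the average spectral measure of random band matrices, J.\ Stat.\ Phys.\ 144 (2011).

\bibitem{YY} H.-T.~Yau, J.~Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.

\end{thebibliography}
\end{document}
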